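\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\EE}{\mathbb{E}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\1}{\mathbf{1}}

\title{The pattern profile of a random permutation\\ obeys a local limit theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\maketitle

\begin{abstract}
We solve the local limit problem for the joint distribution of all pattern counts in a uniformly random permutation. The $k$-profile of a permutation records how often each pattern of size $k$ occurs in it. Its entries fluctuate on several scales and are tied by polynomial identities. For every fixed $k$, we determine the probability of each individual profile, up to an error that is negligible compared to the largest such probability. The limit law has a smooth density, which is not Gaussian for $k\ge3$. As an application, whenever $n$ satisfies the necessary divisibility conditions, the number of permutations of size $n$ that contain the six patterns of size three equally often is $(c+o(1))\,n!/n^{11}$ for a constant $c>0$.
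\end{abstract}

\section{Introduction}

Pattern counts are among the most basic statistics of a permutation. Any $k$ entries of $\sigma\in S_n$ appear in one of $k!$ relative orders, called \emph{patterns}. We write $N_\pi=N_\pi(\sigma)$ for the number of sets of entries that form the pattern $\pi$, and call $(N_\pi)_{\pi\in S_k}$ the \emph{$k$-profile} of $\sigma$. For example, in
\[
\sigma=(3,4,9,8,5,2,1,6,7)
\]
each of the six patterns of size three occurs exactly $14$ times. A permutation whose $k$-profile is constant is called \emph{$k$-balanced}.

The profile of a uniformly random permutation is a classical object, since rank statistics such as Kendall's $\tau$ and Spearman's $\rho$ are linear functions of it. B\'ona~\cite{Bon07} proved that a single count is asymptotically normal. Janson, Nakamura and Zeilberger~\cite{JNZ15} proved the joint central limit theorem and found that the limiting covariance matrix has rank only $(k-1)^2$. Even-Zohar explained what happens in the other directions:

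\begin{theorem}[\cite{Eve20}]
There is an orthogonal decomposition $\R^{S_k}=U_0\oplus\dots\oplus U_{k-1}$ such that, for every nonzero $v\in U_r$, the second moment of $\sum_\pi v_\pi N_\pi$ is $\Theta(n^{2k-r})$.
\end{theorem}

These results say little about the probability of one exact profile. Even deciding whether it is positive can be delicate. Cooper and Petrarca~\cite{CP08} raised this question for the balanced profile, and it was answered by Beniamini, Lavee and Linial:

\begin{theorem}[\cite{BLL25}]\label{thm:bll}
For $n\ge3$, a $3$-balanced permutation of size $n$ exists if and only if $n\equiv0,1,9,20,28,29\pmod{36}$. For $n\ge k\ge4$ there are no $k$-balanced permutations.
\end{theorem}

To count the permutations with a given profile, one needs a local limit theorem. For $k=2$ it concerns the number of inversions and is well known, see~\cite{LP03}. For subgraph counts in dense random graphs, a line of work~\cite{GK16,Ber18,SS22} led to the joint local limit theorem of Sah, Sawhney and Zhu~\cite{SSZ24}, whose limit is a nonlinear image of a finite-dimensional Gaussian vector. For permutation profiles the closest result we know is due to Schein~\cite{Sch26}. It shows that, for large $C$, there are $\Theta(n!\,n^{-(k-1)^2/2})$ permutations whose $k$-pattern counts are within $Cn^{k-1}$ of each other. To our knowledge, the probabilities of exact $k$-profiles have not been determined for any $k\ge3$, even up to a constant factor.

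In this paper we prove the local limit theorem for every $k$. To state it, we first discard the redundant counts. The direct sum $\pi\oplus\tau$ is obtained by placing $\tau$ after and above $\pi$. Every permutation is uniquely a direct sum of indecomposable \emph{blocks}, so it can be read as a word whose letters are blocks. Fix a total order on the letters. A pattern is \emph{Lyndon} if its word is lexicographically smaller than all of its proper suffixes. Let $\cL$ be the set of Lyndon patterns of sizes $2,\dots,k$, and let
\[
\ell:=|\cL|\;,\qquad N:=(N_\pi)_{\pi\in\cL}\;.
\]
For $k=2,3,4$ we have $\ell=1,5,22$. Given $n\ge k$, the vector $N$ and the $k$-profile determine each other (see~\cite{Var14,GKMP23} and Section~\ref{sec:coordinates}).

\begin{theorem}\label{thm:main}
Fix $k\ge2$ and let $\sigma$ be uniform in $S_n$. There exist an exponent $E_k\in\frac12\Z$, a smooth probability density $g$ on $\R^\ell$ and polynomial bijections $T_n:\R^\ell\to\R^\ell$ with constant Jacobian $\pm n^{-E_k}$, such that $T_n(N)$ converges in distribution to the law with density $g$ and
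\[
\sup_{a\in\Z^\ell}\Big|n^{E_k}\Pr[N=a]-g\big(T_n(a)\big)\Big|\longrightarrow0\;.
\]
\end{theorem}

The maps $T_n$ are built from joint cumulants, and the coordinates of the limit are finite sums of multiple Wiener integrals. The exponent is given in~\eqref{eq:exponent} and can be computed by finite linear algebra. In particular, $E_2=3/2$ and $E_3=11$.

\begin{corollary}\label{cor:atoms}
The most common $k$-profile is shared by $(\max g+o(1))\,n!/n^{E_k}$ permutations. Two independent uniform permutations have the same $k$-profile with probability $(\int g^2+o(1))/n^{E_k}$.
\end{corollary}

We also obtain the counting version of Theorem~\ref{thm:bll}:

\begin{theorem}\label{thm:balanced}
There exists $c>0$ such that, for $n\equiv0,1,9,20,28,29\pmod{36}$, the number of $3$-balanced permutations of size $n$ is $(c+o(1))\,n!/n^{11}$.
\end{theorem}

Some natural questions remain. We give no rate of convergence, and we do not know a closed formula for $E_k$. It would also be interesting to describe the set where $g$ is positive.

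\paragraph{Proof strategy}
The plan comes from the work of Cornacchia and H\k{a}z\l{}a~\cite{CH20} on intransitive dice, which builds on Polymath~\cite{Pol22}. They also study order comparisons whose interesting fluctuations appear only after a dominant linear statistic is fixed. They apply Fourier inversion on a lattice whose offset depends on another coordinate. To bound the characteristic function, they cut the range of faces into many disjoint intervals and form an alternating sum of four phases in each. The alternating sum cancels the part of the phase that they cannot control, and what survives is often far from the integers.

We view $\sigma$ as a set of $n$ random points in the unit square and use many disjoint small squares along the diagonal. In each of them we set up $s$ ways of moving a few points, and we take the alternating sum of the $2^s$ resulting phases. The moves are designed to cancel all products of simpler statistics, and with them all interactions between different squares. Each square then reduces the characteristic function by a constant factor. The passage to alternating sums by Cauchy--Schwarz, and the Taylor expansion of the remainder, follow the decoupling arguments of~\cite{Ber18,SS22}.

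The main difficulty is to show that something survives the cancellation at every frequency. This requires three algebraic facts:
\begin{enumerate}
\item There are coordinates in which no linear combination has a leading term made only of products. They play the role that Janson's graph factors~\cite{Jan94} play in~\cite{SSZ24}.
\item Each statistic is detected by a whole interval of values of $s$, so no range of frequencies is missed.
\item Integer moves can isolate each Lyndon count with coefficient one, so there are no hidden congruences.
\end{enumerate}

\paragraph{Organization}
Section~\ref{sec:outline} states the main lemmas and deduces the theorems from them. Section~\ref{sec:decay} contains the estimate of the characteristic function, and Section~\ref{sec:algebra} the algebraic constructions.

\paragraph{Notation}
We write $[s]=\{1,\dots,s\}$, $e(x)=\exp(2\pi\mathrm{i}x)$, $|\pi|$ for the size of a pattern and $|u|$ for the maximum norm of a vector. Lebesgue measure on $[0,1]^2$ is $\lambda$, and points of the square are $z=(x,y)$. A \emph{permuton} is a probability measure on the square with uniform marginals. For signed measures $\nu_a$ we put $h[\nu_1,\dots,\nu_s]:=\int h\,\mathrm{d}\nu_1\cdots\mathrm{d}\nu_s$. Constants $c,C>0$ and those in $\cO(\cdot)$ may depend on $k$ and other fixed parameters, but never on $n$ or on the frequency.

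\section{Proof outline}\label{sec:outline}

\subsection{Reduction to independent points}

For a probability measure $\mu$ on the square, let $t_\pi(\mu)$ be the probability that $|\pi|$ independent samples from $\mu$ form the pattern $\pi$. Ties are broken by independent uniform labels attached to every coordinate of every sample. Let $\cA_d$ be the span of the constants and the functions $t_\pi$ with $|\pi|\le d$. Elements of these spaces are called \emph{statistics}. Clearly $\cA_d\cA_{d'}\subseteq\cA_{d+d'}$. Replacing each labelled coordinate by its quantile turns $\mu$ into a permuton $\mu^*$, and $f(\mu^*)=f(\mu)$ for every statistic $f$.

We take $\sigma$ to be the pattern of $n$ independent uniform points, and let $\mu_n$ be their empirical measure. Grouping the samples from $\mu_n$ by their repetitions gives, for $|\pi|=j$ and some constants $c_{\pi\tau}$,
\begin{equation}\label{eq:counts}
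n^jt_\pi(\mu_n)=j!\,N_\pi+\sum_{|\tau|<j}c_{\pi\tau}N_\tau\;.
\end{equation}

Let $S$ be a finite set. A \emph{chamber} is a region of tuples $z_S=(z_a)_{a\in S}$ on which the order of the $x_a$ and the order of the $y_a$ are both fixed. A \emph{kernel} on $S$ is a function that is a polynomial on each chamber. At ties we define it by averaging these polynomials over the random tie-breaking. It has \emph{degree at most $d$} if the polynomials have degree at most $d$ in each coordinate, and it is an \emph{order kernel} if they are constants. An example is $\1_\pi$, the indicator that the points form the pattern $\pi$.

A kernel is \emph{decomposable} if it is a sum of products $h'(z_T)h''(z_{S\setminus T})$ of kernels, with $\emptyset\ne T\ne S$. For $|S|=1$ only zero is decomposable. Since chambers are open,
\begin{equation}\label{eq:tensor}
\begin{split}
\{\text{kernels}\}&=\{\text{order kernels}\}\otimes\R[z_S]\;,\\
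\{\text{decomposable kernels}\}&=\{\text{decomposable order kernels}\}\otimes\R[z_S]\;,
\end{split}
\end{equation}
where a decomposable order kernel is a sum of such products of order kernels.

Every $f\in\cA_d$ can be written as $f(\mu)=h[\mu,\dots,\mu]$ for a symmetric order kernel $h$ on $[d]$. Let
\[
\partial^sf(z_1,\dots,z_s):=\frac{d!}{(d-s)!}\,h[\delta_{z_1}-\lambda,\dots,\delta_{z_s}-\lambda,\lambda,\dots,\lambda]
\]
be its mixed derivative at $\lambda$, with $\partial^sf=0$ for $s>d$. This is a symmetric kernel of degree at most $d$, and
\begin{equation}\label{eq:taylor}
f(\mu)=\sum_{s=0}^d\frac1{s!}\,\partial^sf[\mu-\lambda,\dots,\mu-\lambda]\;.
\end{equation}
The \emph{order} of $f$ is the least $s\ge0$ with $\partial^sf\ne0$, and it is infinite for $f=0$. For $s\ge1$, let $D_sf$ be the class of $\partial^sf$ modulo decomposable kernels. The Leibniz rule gives
\begin{equation}\label{eq:leibniz}
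D_s(f_1f_2)=f_1(\lambda)D_sf_2+f_2(\lambda)D_sf_1\;.
\end{equation}
In particular, $D_s$ vanishes on polynomials in elements of $\cA_{s-1}$. If $|\pi|=s\ge2$, then $D_st_\pi$ is the class of $s!\,\1_\pi$.

\subsection{Choosing the coordinates}\label{sec:coordinates}

We begin with a known fact~\cite{Var14,GKMP23} and recall its short proof.

\begin{claim}\label{cl:lyndon}
Every $t_\tau$ is a polynomial in those $t_\pi$ for which $\pi$ is Lyndon and $2\le|\pi|\le|\tau|$.
\end{claim}
\begin{proof}
Write $\tau$ as a nonincreasing concatenation of Lyndon words $\pi_1,\dots,\pi_m$. The product $\prod_it_{\pi_i}$ is a positive combination of the $t_{\tau'}$ such that $\tau'$ can be partitioned into occurrences of $\pi_1,\dots,\pi_m$. An occurrence of an indecomposable pattern lies inside one block. Hence $\tau'$ either has fewer blocks than $\tau$, or is a shuffle of the words $\pi_i$. The lexicographically largest shuffle is $\tau$ itself~\cite[Theorem~6.1]{Reu93}. The claim follows by induction on the number of blocks and the lexicographic order, since the pattern of size one has density one.
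\end{proof}

By~\eqref{eq:counts}, Claim~\ref{cl:lyndon} and induction, every count $N_\tau$ is a polynomial in the Lyndon counts of size at most $|\tau|$, with coefficients depending on $n$. The next two lemmas are proved in Section~\ref{sec:algebra}.

\begin{lemma}\label{lem:coordinates}
There exist linearly independent statistics $(w_\pi)_{\pi\in\cL}$ such that:
\begin{enumerate}
\item $t_\pi-w_\pi$ is a polynomial in elements of $\cA_{|\pi|-1}$. If $|\pi|\le3$, then $w_\pi\in\cA_3$.
\item If $f$ is a nonzero linear combination of the $w_\pi$ and $r$ is its order, then $r\ge1$ and $D_rf\ne0$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:descent}
If a statistic $f$ satisfies $D_sf=0$, then there exists $\tilde f\in\cA_{s-1}$ such that $D_t(f-\tilde f)=0$ for all $1\le t\le s$.
\end{lemma}

Let $W_j$ be the span of the $w_\pi$ with $|\pi|\le j$, and from now on fix $d\ge k$ with $W_k\subseteq\cA_d$. The space $W_k$ carries two flags: the subspaces $W_j$, and the subspaces of statistics of order at least $r$. Any two flags have a common basis. Thus there is a basis $Y_1,\dots,Y_\ell$ such that each of these subspaces is spanned by the basis elements that it contains. Let $r_\alpha$ be the order of $Y_\alpha$, and let its \emph{size} $j_\alpha$ be the least $j$ with $Y_\alpha\in W_j$. Since $D_s$ vanishes on $W_{s-1}$, we have $1\le r_\alpha\le j_\alpha$.

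Let $V_j$ be the span of the $Y_\alpha$ of size $j$. Subtracting from each $w_\pi$ an element of $W_{|\pi|-1}$, we may assume that $w_\pi\in V_{|\pi|}$. Lemma~\ref{lem:coordinates} remains valid.

\begin{corollary}\label{cor:no-gaps}
Suppose that $f\in W_j$ has a nonzero coefficient on some $Y_\alpha$ of size $j$. Then $D_sf\ne0$ for all $r_\alpha\le s\le j$.
\end{corollary}
\begin{proof}
Suppose that $D_sf=0$ and take $\tilde f$ from Lemma~\ref{lem:descent}. It is a polynomial in the $w_\pi$ with $|\pi|<s$, all of which vanish at $\lambda$. By~\eqref{eq:leibniz} we may replace it with its linear part, which lies in $W_{s-1}$. By Lemma~\ref{lem:coordinates}, $f-\tilde f$ then has order greater than $s$. Hence its coefficient on $Y_\alpha$ is zero. But this coefficient is the same as that of $f$, because $s-1<j$.
\end{proof}

Put $X_\pi:=n^{|\pi|}w_\pi(\mu_n)/|\pi|!$. By~\eqref{eq:counts} and Lemma~\ref{lem:coordinates},
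\begin{equation}\label{eq:triangular}
X_\pi=N_\pi+R_{\pi,n}\big((N_\tau)_{\tau\in\cL,\,|\tau|<|\pi|}\big)
\end{equation}
for some polynomials $R_{\pi,n}$. This defines a polynomial bijection $a\mapsto X(a)$ of $\R^\ell$ with Jacobian one. Let $T_n$ be its composition with the linear change of basis for which
\[
T_n(N)=\big(n^{r_\alpha/2}Y_\alpha(\mu_n)\big)_{\alpha\in[\ell]}\;.
\]
After multiplying $Y_1$ by a constant, the Jacobian of $T_n$ is $\pm n^{-E_k}$, where
\begin{equation}\label{eq:exponent}
E_k:=\sum_{\alpha=1}^\ell\Big(j_\alpha-\frac{r_\alpha}2\Big)\;.
\end{equation}
Here $\sum_\alpha j_\alpha=\sum_{\pi\in\cL}|\pi|$. By Lemma~\ref{lem:coordinates} and~\eqref{eq:leibniz}, the number of $\alpha$ with $r_\alpha\le s$ is the rank of $(D_1,\dots,D_s)$ on $\cA_k$.

\subsection{Bounding the characteristic function}

For $\vartheta\in[-1/2,1/2]^\cL$, define a statistic $f$ and a vector $u\in\R^\ell$ by
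\begin{equation}\label{eq:frequency}
f=\sum_{\pi\in\cL}\vartheta_\pi\frac{n^{|\pi|}}{|\pi|!}\,w_\pi=\sum_{\alpha=1}^\ell u_\alpha n^{r_\alpha/2}Y_\alpha\;.
\end{equation}
Let $\Omega_n$ be the set of vectors $u$ that arise in this way. Since $r_\alpha/2<j_\alpha$, it contains any fixed ball once $n$ is large. Let $\varphi_n(u):=\EE e(u\cdot T_n(N))=\EE e(f(\mu_n))$. Our main estimate is proved in Section~\ref{sec:decay}:

\begin{lemma}\label{lem:main}
For every $A>0$ we have $|\varphi_n(u)|=\cO\big((1+|u|)^{-A}\big)$, uniformly in $n$ and $u\in\Omega_n$.
\end{lemma}

We combine it with ordinary convergence in distribution.

\begin{claim}\label{cl:weak}
If $Y$ is a statistic of order $r$, then $n^{r/2}Y(\mu_n)$ is bounded in $L^2$, and the terms of~\eqref{eq:taylor} with $s>r$ contribute $\cO(n^{-1/2})$ to it in $L^2$. Furthermore, $T_n(N)$ converges in distribution.
\end{claim}
\begin{proof}
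The first statement follows from Lemma~\ref{lem:moments} below. For the second we use the theorem of Dynkin and Mandelbaum~\cite{DM83}. It says that if $Z_1,Z_2,\dots$ are iid, and each $h_m$ is symmetric, square integrable and has mean zero in each of its $m$ variables, then the sums $n^{-m/2}\sum h_m(Z_{i_1},\dots,Z_{i_m})$ over distinct indices converge jointly to the multiple Wiener integrals $I_m(h_m)$.

The Hoeffding decomposition writes $n^{r/2}Y(\mu_n)$ as an orthogonal sum of such expressions for $0\le m\le d$. Each $h_m$ in it is a Laurent polynomial in $\sqrt n$ whose coefficients are fixed bounded functions. The $L^2$ bound excludes positive powers of $n$. Hence each $h_m$ converges in $L^2$ and the theorem applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:atoms}}

Let $a\in\Z^\ell$. If $N\ne a$, take a pattern $\pi$ of least size with $N_\pi\ne a_\pi$. By~\eqref{eq:triangular}, $X_\pi-X_\pi(a)$ is a nonzero integer. Therefore
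\[
\Pr[N=a]=\int_{[-1/2,1/2]^\cL}\EE e\big(\vartheta\cdot(X-X(a))\big)\,\mathrm{d}\vartheta
=n^{-E_k}\int_{\Omega_n}\varphi_n(u)\,e\big(-u\cdot T_n(a)\big)\,\mathrm{d}u\;.
\]
By Claim~\ref{cl:weak}, $\varphi_n$ converges pointwise to the characteristic function $\varphi$ of the limit law, and $\varphi$ inherits the bound of Lemma~\ref{lem:main}. So the limit law has a smooth density $g$ that tends to zero at infinity. For every $a$,
\[
\Big|n^{E_k}\Pr[N=a]-g(T_n(a))\Big|\le\int_{\R^\ell}\big|\varphi_n\1_{\Omega_n}-\varphi\big|\;,
\]
and the right-hand side tends to zero by dominated convergence. This proves Theorem~\ref{thm:main}.

Once the $a_\tau$ with $|\tau|<j$ are fixed, the coordinates of $T_n(a)$ of size $j$ range over a translate of a lattice whose mesh tends to zero. Hence every point of $\R^\ell$ is within $o(1)$ of $T_n(\Z^\ell)$, which gives the first part of the corollary. For the second,
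\[
n^{E_k}\sum_a\Pr[N=a]^2=\EE g(T_n(N))+o(1)=\int g^2+o(1)\;.\tag*{$\square$}
\]

\subsection{Proof of Theorem~\ref{thm:balanced}}

Let $k=3$. Since $\dim\cA_3\le6$, we have $\cA_3=\R\oplus W_3$. The constant and the five Lyndon densities are also linearly independent, by the argument at the end of Section~\ref{sec:cumulants}, so they span $\cA_3$. Thus $T_n$ can be taken affine, and the $3$-profile is an affine function of $N$. It follows that $\sigma$ is $3$-balanced if and only if $N=\EE N$. The vector $\EE N$ is integral if and only if $2\mid\binom n2$ and $6\mid\binom n3$, which is the stated congruence.

By the rank formula of~\cite{JNZ15}, $\partial^1$ has rank four on $\cA_3$. So four of the $Y_\alpha$ have order one. To identify the fifth, put
\[
\chi(x_1,x_2,x_3):=\sgn(x_1-x_2)+\sgn(x_2-x_3)+\sgn(x_3-x_1)\;,
\]
and let $Y$ be the statistic with order kernel $\chi(x_1,x_2,x_3)\chi(y_1,y_2,y_3)$, introduced in~\cite{FL82}. Integrating $\chi$ over $x_3$ gives $\psi(x_1,x_2):=\sgn(x_1-x_2)-2(x_1-x_2)$, which has mean zero in each variable. So $Y$ has order two and $\partial^2Y=6\Psi$, where $\Psi(z_1,z_2):=\psi(x_1,x_2)\psi(y_1,y_2)$. The fifth basis element is a multiple of $Y$. The element of size two is a multiple of $t_{21}-1/2$ and has order one. Hence
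\[
E_3=\tfrac32+3\cdot\tfrac52+2=11\;.
\]

The kernel $\Psi$ vanishes on the diagonal. By Claim~\ref{cl:weak}, $T_n(\EE N)=\EE T_n(N)\to0$. The limit law is that of $(G,Z)$, where $G$ is a nondegenerate Gaussian vector of four first-order Wiener integrals and $Z$ is a nonzero multiple of $I_2(\Psi)$. It remains to show that $c:=g(0)=\int\varphi$ is positive.

Split the underlying white noise into its independent even and odd parts under the reflection $x\mapsto1-x$. The space $\partial^1\cA_3$ is invariant under this reflection. So, after a linear change of variables, $G=(G_+,G_-)$, where $G_+$ depends on the even part and $G_-$ on the odd part. Reflecting both arguments changes the sign of $\Psi$, so $Z$ is bilinear in the two parts. Given the even part, $(G_-,Z)$ is therefore a centered Gaussian vector, and
\[
\varphi(u_+,v)=\EE\big[e(u_+\cdot G_+)\exp(-Q(v))\big]\;,
\]
where $Q$ is a nonnegative quadratic form determined by the even part.

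For fixed $v$, this is the Fourier transform of the density of $G_+$ multiplied by $\EE[\exp(-Q(v))\mid G_+=\cdot\,]$. That product is continuous and strictly positive. By Fourier inversion, $\int\varphi(u_+,v)\,\mathrm{d}u_+>0$ for every $v$, and so $g(0)>0$.\qed

\section{Decay of the characteristic function}\label{sec:decay}

In this section we prove Lemma~\ref{lem:main}. We start with a moment bound. We then describe the systems of moves that we need, show that they force decay, and choose a suitable system for each frequency.

\subsection{Tools}

\begin{lemma}\label{lem:moments}
Let $\xi_a=\sum_m\xi_{a,m}$ for $a\in[t]$, where the $\xi_{a,m}$ are random signed measures with mean zero and total variation $\cO(1)$, and the tuples $(\xi_{a,m})_{a\in[t]}$ are independent for different $m$. Suppose that $\sum_m\Pr[\xi_{a,m}\ne0]\le v_a$, where $v_a\ge1$. Then, for every bounded measurable $h$ and fixed even $q$,
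\[
\big\|h[\xi_1,\dots,\xi_t]\big\|_{L^q}=\cO\big(\sup|h|\cdot\sqrt{v_1\cdots v_t}\big)\;.
\]
\end{lemma}
\begin{proof}
Expand the $q$-th power as a sum over assignments of indices $m$ to $qt$ slots. If some index is used exactly once, the term has mean zero. Group the other terms by the partition of the slots into classes with equal index. Summing over the index of one class contributes at most a constant times the smallest $v_a$ in that class. Each class has at least two slots, so this smallest value is at most the product of $\sqrt{v_a}$ over its slots.
\end{proof}

\begin{definition}
An \emph{$(s,J,b)$-test} is a family of finitely supported integer-valued measures $\nu_a^i$ on the square, for $a\in[s]$ and $i\in[J]$, such that:
\begin{enumerate}
\item Each $\nu_a^i$ has total mass zero and total variation at most $b$. Its atoms are at distance at least $J^{-b}$ from each other and from the boundary.
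\item If $a\ne a'$, then atoms of $\nu_a^i$ and $\nu_{a'}^{i'}$ differ by at least $J^{-b}$ in both coordinates.
\end{enumerate}
The test \emph{diagonalizes} a kernel $h$ on $[s]$ if $h[\nu_1^{i_1},\dots,\nu_s^{i_s}]=0$ unless $i_1=\dots=i_s$. We abbreviate $h[\nu^i]:=h[\nu_1^i,\dots,\nu_s^i]$.
\end{definition}

One should think of $\nu_a^i$ as a move that takes points from its negative atoms to its positive atoms. For a kernel $h$ of degree at most $d$, let $\|h\|_*$ be its distance in the supremum norm from the decomposable kernels of degree at most $d$. The following lemma is proved in Section~\ref{sec:tests}.

\begin{lemma}\label{lem:tests}
There exists a constant $b_0>2d^2$ such that the following holds for $2\le s\le k$ and all large $J$.
\begin{enumerate}
\item For every kernel $h$ on $[s]$ of degree at most $d$, there is an $(s,J,b_0)$-test with $|h[\nu^i]|\ge cJ^{-2d^2}\|h\|_*$ for all $i$.
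\item For every Lyndon pattern $\pi$ of size $s$, there is an $(s,J,b_0)$-test such that, for all $i$, $\1_\pi[\nu^i]=1$ and $\1_\tau[\nu^i]=0$ for every other Lyndon pattern $\tau$ of size $s$.
\end{enumerate}
These tests diagonalize all kernels of degree at most $d$ and vanish on the decomposable ones.
\end{lemma}

\subsection{From tests to decay}

\begin{lemma}\label{lem:decoupling}
For every $b$ there exists $B=B(b)$ with the following property. Let $f',f''\in\cA_d$, $1\le s\le d$ and $\Lambda\ge1$, and consider an $(s,J,b)$-test that diagonalizes $\partial^sf'$. Put
\[
\beta_i:=n^{-s}\partial^sf'[\nu^i]\;,\qquad\gamma:=\min_i\dist(\beta_i,\Z)\;.
\]
Suppose that, for all $t$,
\begin{equation}\label{eq:hypotheses}
\|\partial^tf'\|_\infty\le J^b\gamma n^s\;,\qquad
\|\partial^tf''\|_\infty\le\Lambda n^{t/2}\;,\qquad
\gamma n^{s/2}\ge\Lambda J^B\;.
\end{equation}
Then $f=f'+f''$ satisfies $|\EE e(f(\mu_n))|=\cO(J^{-A})$ for every fixed $A$.
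\end{lemma}

\begin{proof}
We may assume that $J$ is large. Let $c_0<1$ be a small constant and put
\[
\rho:=J^{-b-d-1}\;,\qquad
v_i:=\max\Big(1,\big(c_0/\dist(\beta_i,\Z)\big)^{2/s}\Big)\;.
\]
By~\eqref{eq:hypotheses}, we have $v_i\le\gamma^{-2/s}\le nJ^{-2B/d}$. In particular $\sqrt n\ge J^{B/d}$.

\medskip\noindent\textbf{Step 1: The moves.}
Fix $(a,i)$ and list the positive and negative atoms of $\nu_a^i$ with multiplicities. This gives two points of $([0,1]^2)^L$ for some $L\le b$. The cubes of side $2\rho$ around them are disjoint, and each has measure $p=(2\rho)^{2L}$. Consider the measure-preserving involution that exchanges these cubes by translation and fixes everything else.

Reserve for $(a,i)$ a collection of $\lceil v_i/p\rceil$ \emph{packets}, each consisting of $L$ of the indices of our $n$ random points. In total we need $\cO(J\rho^{-2b}\cdot nJ^{-2B/d})$ indices, so for large $B$ all packets can be disjoint. Produce two versions of each packet, numbered $0$ and $1$. For each version independently, apply the involution with probability $1/2$.

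Let $\zeta_{a,i}$ be the counting measure of version $1$ minus that of version $0$, summed over the packets of $(a,i)$. Moving its points to the nearest atoms of $\nu_a^i$ turns $\zeta_{a,i}$ into $S_{a,i}\nu_a^i$. Here the $S_{a,i}$ are independent, and each is a sum of $\lceil v_i/p\rceil$ iid symmetric variables in $\{-1,0,1\}$ that are nonzero with probability $p$.

\medskip\noindent\textbf{Step 2: The alternating sum.}
For $\omega\in\{0,1\}^s$, let $\mu^\omega$ be the empirical measure that uses version $\omega_a$ of all packets with first index $a$. Each $\mu^\omega$ has the law of $\mu_n$. Condition on the original points and apply Cauchy--Schwarz once for each $a$. Together with Jensen's inequality, this gives
\begin{equation}\label{eq:box}
|\EE e(f(\mu_n))|^{2^s}\le\EE e(\Delta)\;,\qquad
\Delta:=\sum_{\omega\in\{0,1\}^s}(-1)^{s-\sum_a\omega_a}f(\mu^\omega)\;.
\end{equation}

For $i\in[J]$, let $\xi_i$ be the sum of $\delta_z-\lambda$ over version $0$ of all packets with second index $i$. Let $\xi_0$ be the same sum over the unreserved points. The data belonging to different $i\in\{0,\dots,J\}$ are independent, and
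\[
n(\mu^\omega-\lambda)=\sum_{i=0}^J\xi_i+\sum_{a,i}\omega_a\zeta_{a,i}\;.
\]
By~\eqref{eq:taylor}, $\Delta$ is a sum of $\cO(J^d)$ bounded multiples of terms $n^{-t}\partial^tf[\cdots]$. The arguments of each term are among the $\xi_i$ and $\zeta_{a,i}$, and every $a\in[s]$ occurs at least once. By Lemma~\ref{lem:moments}, such a term with a function $h$ in place of $\partial^tf$ has $L^q$ norm
\[
\cO\big(\sup|h|\cdot n^{-t}\gamma^{-1}n^{(t-s)/2}\big)\;.
\]
By~\eqref{eq:hypotheses}, this is $\cO(J^{-B})$ for the terms coming from $f''$. It is $\cO(J^bn^{-1/2})$ for the terms coming from $f'$ with $t>s$.

The remaining terms are $n^{-s}\partial^sf'[\zeta_{1,i_1},\dots,\zeta_{s,i_s}]$, each with coefficient one. Moving the points to the nearest atoms does not change their chamber. So it changes the value of $\partial^sf'$ by $\cO(\rho\|\partial^sf'\|_\infty)$, and it changes the term by $\cO(\rho J^b)$ in $L^q$. Since the test diagonalizes $\partial^sf'$, for large $B$ we obtain
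\begin{equation}\label{eq:diagonal}
\Delta=\sum_{i=1}^J\beta_i\Pi_i+R\;,\qquad\Pi_i:=\prod_{a=1}^sS_{a,i}\;.
\end{equation}
The remainder $R$ is a sum of $\cO(J^d)$ terms. Each has $L^q$ norm $\cO(J^{-d-1})$ for every fixed $q$, and depends on the data of at most $d$ values of $i$.

\medskip\noindent\textbf{Step 3: One factor for each $i$.}
We claim that $|\EE e(\beta_i\Pi_i)|\le1-c$. The variable $\Pi_i$ is symmetric and integer-valued, with $\EE\Pi_i^2=\Theta(v_i^s)$ and $\EE\Pi_i^4=\cO(v_i^{2s})$. If $\dist(\beta_i,\Z)\le c_0$, expanding the cosine gives
\[
\EE e(\beta_i\Pi_i)=1-\Theta(c_0^2)+\cO(c_0^4)\;,
\]
which suffices for small $c_0$. Otherwise $v_i=1$, and $\Pi_i$ takes each of the values $0$ and $1$ with probability bounded below. The claim then follows from $\dist(\beta_i,\Z)>c_0$.

Finally, expand $e(R)$ in its Taylor series up to degree $q-1$. The error has mean absolute value $\cO(J^{-q})$. The Taylor polynomial is a sum of $\cO(J^{dq})$ terms, each with bounded $L^1$ norm and depending on at most $dq$ values of $i$. By~\eqref{eq:diagonal} and independence,
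\[
|\EE e(\Delta)|=\cO\big(J^{-q}+J^{dq}(1-c)^{J-dq}\big)\;.
\]
Taking $q\ge2^sA$ and using~\eqref{eq:box} completes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

Let $f$ be as in~\eqref{eq:frequency}. We may assume that $|u|$ is large. Since $|u|=\cO(n^k)$, so is $n$. Put
\[
\Gamma:=B(b_0)+b_0+1\;,\qquad b_1:=\Gamma(\ell+1)+1\;,\qquad J:=\lfloor|u|^\epsilon\rfloor\;,
\]
where the constant $\epsilon>0$ is so small that
\begin{equation}\label{eq:J}
J^{2b_1+B(b_1)}\le\min\big(|u|,n^{1/3}\big)\;.
\]
It suffices to show that Lemma~\ref{lem:decoupling} applies with this $J$.

\paragraph{Removing the small coordinates}
By the pigeonhole principle, there is $\Lambda_0\in\{1,J^\Gamma,\dots,J^{\Gamma\ell}\}$ such that no $|u_\alpha|$ lies strictly between $\Lambda_0$ and $\Lambda_0J^\Gamma$. Let $f''$ be the part of~\eqref{eq:frequency} with $|u_\alpha|\le\Lambda_0$. Since $\partial^tY_\alpha=0$ for $t<r_\alpha$, the second condition of~\eqref{eq:hypotheses} holds with $\Lambda:=\Lambda_0J$.

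Write $f':=f-f''=\sum_\alpha\theta_\alpha Y_\alpha$ and $M:=\max_\alpha|\theta_\alpha|$. Then $M>0$ by~\eqref{eq:J}, and $\|\partial^tf'\|_\infty=\cO(M)$ for all $t$.

\paragraph{Choosing the size}
We use constants $1=\eta_2>\eta_3>\dots>\eta_{k+1}>0$, each sufficiently small in terms of the previous one. Let $j$ be the largest size for which some $\alpha$ with $j_\alpha=j$ has $|\theta_\alpha|\ge\eta_jM$.

Consider the compact set of elements of $W_j$ whose coefficients are all at most one in absolute value, with some coefficient of size $j$ at least $\eta_j$ in absolute value. By Corollary~\ref{cor:no-gaps} and compactness, there is $c_j>0$ with the following property. Every $\phi$ in this set has a nonzero coefficient on some $Y_\alpha$ of size $j$ such that $\|\partial^s\phi\|_*\ge c_j$ for all $r_\alpha\le s\le j$.

The statistic $f'/M$ is such a $\phi$ plus terms of larger size, whose coefficients are at most $\eta_{j+1}$. As $\eta_{j+1}$ is small, we get $\alpha$ with $\theta_\alpha\ne0$ such that $r:=r_\alpha$ satisfies
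\begin{equation}\label{eq:range}
\|\partial^sf'\|_*\ge cM\quad\text{for }r\le s\le j\;,\qquad\qquad
\Lambda_0J^\Gamma n^{r/2}\le M=\cO(n^j)\;.
\end{equation}
The lower bound on $M$ holds because $|u_\alpha|\ge\Lambda_0J^\Gamma$. The upper bound holds because all coefficients of $f$ of size $j$ are $\cO(n^j)$.

Let $c_*>0$ be a constant such that $M\le c_*n^s$ implies $|\beta_i|\le1/2$ for every $(s,J,b_0)$-test. We distinguish three cases.

\paragraph{Case 1: $\Lambda_0J^\Gamma n^{s/2}\le M\le c_*n^s$ for some $r\le s\le j$}
If $s\ge2$, apply the first part of Lemma~\ref{lem:tests} to $\partial^sf'$. If $s=1$, then $\partial^1f'$ is a polynomial with mean zero and norm $\Theta(M)$. Its values at some two points $z,z'\in[1/4,3/4]^2$ differ by at least $cM$, and such points are at distance bounded below. We take $\nu_1^i=\delta_z-\delta_{z'}$ for all $i$.

In both situations $\gamma\ge cJ^{-2d^2}Mn^{-s}$. Since $b_0>2d^2$, the first condition of~\eqref{eq:hypotheses} holds with $b=b_0$. The third holds because $\gamma n^{s/2}\ge\Lambda_0J^{\Gamma-b_0}=\Lambda J^{B(b_0)}$.

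\paragraph{Case 2: $M>c_*n^j$}
Let $\pi$ maximize $|\vartheta_\pi|$ among Lyndon patterns of size $j$. Then $|\vartheta_\pi|\ge c\eta_jMn^{-j}$. Modulo decomposable kernels,
\[
n^{-j}\partial^jf'\equiv\sum_{\tau\in\cL,\,|\tau|=j}\vartheta_\tau\1_\tau+\cO\big(\eta_{j+1}Mn^{-j}+\Lambda n^{-j/2}\big)\;.
\]
The two error terms come from larger sizes and from the removal of $f''$. The constants in these two estimates do not depend on the $\eta$'s.

Take $s=j$ and the test from the second part of Lemma~\ref{lem:tests}. Then $|\beta_i-\vartheta_\pi|\le|\vartheta_\pi|/2$. As $|\vartheta_\pi|\le1/2$, we get $\gamma\ge|\vartheta_\pi|/2$, which is bounded below by a constant. Now~\eqref{eq:hypotheses} holds with $b=b_0$, by~\eqref{eq:J} and~\eqref{eq:range}.

\paragraph{Case 3: neither of the above}
Let $s$ be the least integer in $[r,j]$ with $M\le c_*n^s$. Since Case~1 fails, $M<\Lambda_0J^\Gamma n^{s/2}$. So~\eqref{eq:range} gives $s>r$, and therefore $M>c_*n^{s-1}$. By~\eqref{eq:J}, these inequalities force $s=2$. Thus
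\[
r=1\;,\qquad c_*n<M<J^{b_1-1}n\;.
\]
By~\eqref{eq:range} and the intermediate value theorem, there are $z,z'\in[1/4,3/4]^2$ with $\partial^1f'(z)-\partial^1f'(z')=cn$, for a small constant $c\le1/2$. Their distance is at least a constant times $n/M$. Hence $\nu_1^i=\delta_z-\delta_{z'}$ is a $(1,J,b_1)$-test with $\gamma=c$, and~\eqref{eq:hypotheses} holds with $b=b_1$ by~\eqref{eq:J}.\qed

\section{Constructing tests and coordinates}\label{sec:algebra}

It remains to prove Lemmas~\ref{lem:tests}, \ref{lem:coordinates} and~\ref{lem:descent}. The first two proofs adapt classical constructions for free Lie algebras and shuffle algebras, for which we refer to~\cite{Reu93}.

\subsection{Primitive configurations}

Identify a chamber on $T$ with a pair of linear orders of $T$, and let $\cH[T]$ be the free abelian group on these chambers. Multiply two chambers on disjoint sets by placing the second after the first in both orders. Let the product be zero if the sets intersect. This makes $\bigoplus_{T\subseteq S}\cH[T]$ a ring, whose unit is the empty chamber.

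A \emph{configuration} on $S$ is a family $\nu=(\nu_a)_{a\in S}$ of finitely supported integer-valued measures on the plane, such that atoms of different measures share no coordinate. We extend it to larger index sets by zero measures. Let $[\nu]_T\in\cH[T]$ record the mass that $\bigotimes_{a\in T}\nu_a$ gives to each chamber, and call $[\nu]:=\sum_T[\nu]_T$ the \emph{signature}. If we translate $\nu'$ above and to the right of $\nu$ and add the measures, the result has signature $[\nu][\nu']$.

A configuration on a nonempty set $S$ is \emph{primitive} if its signature is $1+p$ with $p\in\cH[S]$. Let $\cP[S]$ be the set of all such $p$. For $p=\sum_\omega p_\omega\omega$ and a kernel $h$ with polynomial pieces $h^\omega$, define the polynomial $\langle p,h\rangle:=\sum_\omega p_\omega h^\omega$.

\begin{lemma}\label{lem:primitive}
Let $|S|\ge2$. The set $\cP[S]$ is a group, and:
\begin{enumerate}
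\item A kernel $h$ on $S$ is decomposable if and only if $\langle p,h\rangle=0$ for all $p\in\cP[S]$.
\item For every Lyndon pattern $\pi$ of size $|S|$, there is $p\in\cP[S]$ with $\langle p,\1_\pi\rangle=1$ and $\langle p,\1_\tau\rangle=0$ for all other Lyndon patterns $\tau$ of that size.
\end{enumerate}
\end{lemma}

\begin{proof}
Negating one measure turns $1+p$ into its inverse $1-p$, and $(1+p)(1+p')=1+p+p'$ for $p,p'\in\cP[T]$. So every $\cP[T]$ is a group. For $p\in\cP[T]$ and $q\in\cP[T']$ on disjoint sets,
\[
(1+p)(1+q)(1-p)(1-q)=1+pq-qp\;,
\]
so $pq-qp\in\cP[T\cup T']$.

Start from any configuration and go through the nonempty sets $T\subseteq S$ in order of increasing size. When we reach $T$, the components of the current signature on nonempty proper subsets of $T$ vanish. So its $T$-component $p_T$ belongs to $\cP[T]$. Multiplying by $1-p_T$ removes this component and affects only supersets of $T$. At the end the signature is $1$, so the original signature is a product of the factors $1+p_T$. Applying this to unit point masses lying in a chamber $\omega$, we get
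\begin{equation}\label{eq:chamber}
\omega=p(\omega)+\big(\text{a sum of products of two or more primitive elements}\big)\;,\qquad p(\omega)\in\cP[S]\;.
\end{equation}

For the first statement, by~\eqref{eq:tensor} we may assume that $h$ is an order kernel. Let $P=\{B_1,\dots,B_m\}$ be a partition of $S$, with its parts listed in some fixed order. A \emph{$P$-product} is an element $p_1\cdots p_m$ with $p_i\in\cP[B_i]$. Exchanging adjacent factors changes a product by one with fewer factors. So by~\eqref{eq:chamber}, the $P$-products over all $P$ span $\cH[S]$.

A $P$-product is the top component of the signature $\prod_i(1+p_i)$, whose $T$-component vanishes unless $T$ is a union of parts of $P$. Hence, for a partition $Q$ and order kernels $h_B$,
\[
\Big\langle p_1\cdots p_m,\prod_{B\in Q}h_B\Big\rangle=
\begin{cases}
0&\text{if $P$ does not refine $Q$,}\\
\prod_i\langle p_i,h_{B_i}\rangle&\text{if $P=Q$.}
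\end{cases}
\]
Taking $P=\{S\}$ shows that decomposable kernels vanish on $\cP[S]$.

Conversely, suppose that $h$ vanishes on $\cP[S]$. Go through the partitions $Q\ne\{S\}$ in order of increasing number of parts. The values of the current kernel on $Q$-products form a multilinear function of the factors. We can therefore cancel them by subtracting a sum of kernels $\prod_{B\in Q}h_B$. This does not affect $\{S\}$ or the partitions treated earlier. At the end nothing is left, so $h$ is decomposable.

For the second statement, forget the labels, so that chambers become patterns and multiplication becomes direct sum. Let $\pi$ be Lyndon with $m$ blocks. Represent the blocks by chambers $\omega_1,\dots,\omega_m$ on sets that partition $S$, and evaluate the standard bracketing of the word $\pi$ at $p(\omega_1),\dots,p(\omega_m)$. The result lies in $\cP[S]$.

The standard bracketing of a Lyndon word equals that word plus an integer combination of lexicographically larger words of the same length~\cite[Theorem~5.1]{Reu93}. By~\eqref{eq:chamber}, all further terms have more than $m$ blocks. Thus the pairings of these elements with the $\1_\tau$, for Lyndon $\tau$, form a unitriangular integer matrix. Inverting it gives the statement.
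\end{proof}

\subsection{Proof of Lemma~\ref{lem:tests}}\label{sec:tests}

Fix a finite generating set of $\cP[[s]]$ that includes the elements from the second part of Lemma~\ref{lem:primitive}. For each $p$ in this set, fix a primitive configuration $\nu$ with signature $1+p$. After a perturbation, no two of its atoms share a coordinate.

Let $K$ be a large constant integer. Consider the grid of mesh $1/(KJ)$ and the squares $Q_i:=((i-1)/J,i/J)^2$. Inside $Q_i$, place an order-preserving copy of $\nu$ in which every atom is replaced by a $(d+1)\times(d+1)$ array of consecutive grid points. We do this so that different arrays have disjoint projections on both axes. Choose also any grid points $z_1^i,\dots,z_s^i\in Q_i$.

A polynomial $F$ of degree at most $d$ in one variable satisfies
\[
\sum_{m=0}^{d+1}(-1)^m\binom{d+1}mF\Big(x+\frac m{KJ}\Big)=0\;.
\]
The two extreme coefficients are $\pm1$. Hence the value of $F$ at any grid point is an integer combination of its values at any $d+1$ consecutive grid points. We apply this in both coordinates. On each array that comes from $\nu_a$ we get an integer-valued measure, of total variation $\cO(1)$, that acts as evaluation at $z_a^i$ on polynomials of degree at most $d$ in each coordinate. Let $\nu_a^i$ be the sum of these measures, weighted by the masses of the atoms of $\nu_a$.

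For every kernel $h$ of degree at most $d$ on a nonempty set $T\subseteq[s]$, we then have
\begin{equation}\label{eq:evaluation}
h\big[(\nu_a^i)_{a\in T}\big]=\langle[\nu]_T,h\rangle(z_T^i)\;.
\end{equation}
This vanishes for $T\ne[s]$. In particular each $\nu_a^i$ has mass zero, and we have an $(s,J,b_0)$-test for a large constant $b_0$.

Suppose that $i_1,\dots,i_s$ are not all equal, and let $T:=\{a:i_a=i_1\}$. Fix the variables outside $T$ at atoms of their measures. As a function of $z_T\in Q_{i_1}^T$, a kernel on $[s]$ then agrees with a kernel on $T$, so its integral vanishes by~\eqref{eq:evaluation}. Thus the test diagonalizes every kernel of degree at most $d$. By~\eqref{eq:evaluation} and Lemma~\ref{lem:primitive}, it vanishes on decomposable kernels and the second statement holds.

For the first statement, Lemma~\ref{lem:primitive} and equivalence of norms in finite dimension give a generator $p$ such that the polynomial $\langle p,h\rangle$ has a coefficient of absolute value at least $c\|h\|_*$. By Lagrange interpolation in its $2s$ variables, its absolute value is at least $cJ^{-2sd}\|h\|_*$ at some grid point of $Q_i^s$. We take this point as $(z_1^i,\dots,z_s^i)$.\qed

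\subsection{Connected kernels}

For a finite set $I$, let $F[I]$ be the space of functions of the relative order of $(x_i)_{i\in I}$. Let $C[I]$ be the orthogonal complement, for the uniform measure on orders, of all products of an element of $F[T]$ and an element of $F[I\setminus T]$ with $\emptyset\ne T\ne I$. Then $C[I]=\R$ if $|I|=1$, and the elements of $C[I]$ have mean zero if $|I|\ge2$.

Indicators of orders multiply by shuffling. The shuffle algebra is freely generated by Lyndon words~\cite[Theorem~6.1]{Reu93}, so $\dim C[I]=(|I|-1)!$. By induction, products of elements of the spaces $C[B]$ over the parts of a partition $P$ span $F[I]$. Since $\sum_P\prod_{B\in P}(|B|-1)!=|I|!$, it follows that
\begin{equation}\label{eq:free}
F[I]=\bigoplus_{P\text{ partition of }I}\ \bigotimes_{B\in P}C[B]\;.
\end{equation}
Let $C_m[B]$ be the space of functions of $x_B$ obtained from $C[B\sqcup[m]]$ by integrating the $m$ extra variables over $[0,1]$.

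\begin{claim}\label{cl:direct}
The space of functions of $x_S$ that are polynomial on each ordering is a direct sum, over partitions $P$ of $S$ and integers $m_B\ge0$, of the spans of the products $\prod_{B\in P}F_B$ with $F_B\in C_{m_B}[B]$.
\end{claim}
\begin{proof}
Apply~\eqref{eq:free} to $I=S\sqcup[m]$ and average over the permutations of $[m]$. Summands in different orbits remain independent. A summand with a part $B\subseteq[m]$ of size at least two averages to zero, because averaging an element of $C[B]$ over the permutations of $B$ gives its mean. The other orbits correspond to the data $(P,(m_B))$ with $\sum_Bm_B\le m$.

Now integrate out the variables in $[m]$, an operation that is unaffected by the averaging. The averaged functions have a basis indexed by an order of $S$ and the numbers of extra variables in its $|S|+1$ gaps. Integration sends this basis to nonzero multiples of the monomials of degree $m$ in the gap lengths, each supported on one ordering. The gap lengths sum to one, so these monomials form a basis of the piecewise polynomials of total degree at most $m$. Letting $m$ grow gives the claim.
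\end{proof}

Applying Claim~\ref{cl:direct} to both $x_S$ and $y_S$, we split the kernels on $S$ into a direct sum indexed by two partitions, with an integer attached to each part. Call a summand \emph{connected} if no nonempty proper subset of $S$ is a union of parts in both partitions, and no singleton part carries the integer zero. A kernel is \emph{connected} if it lies in the sum of the connected summands. This property is invariant under permutations of $S$.

The sum of the other summands contains all decomposable kernels, and all kernels that do not depend on one of the coordinates $x_a$ or $y_a$. Indeed, we can expand each factor of such a kernel separately by Claim~\ref{cl:direct}.

Call a statistic $f$ \emph{connected} if there are finitely many symmetric connected kernels $h_s$, for $s\ge1$, such that
\[
f(\lambda+\xi)=\sum_sh_s[\xi,\dots,\xi]\qquad\text{for every permuton }\lambda+\xi\;.
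\]
Connected statistics form a vector space.

\begin{lemma}\label{lem:connected}
If $f$ is a nonzero connected statistic and $r$ is its order, then $r\ge1$ and $D_rf\ne0$.
\end{lemma}
\begin{proof}
A statistic is determined by its values on permutons, so there is a least $r'\ge1$ with $h_{r'}\ne0$. If $\mu$ has density $1+\cO(\epsilon)$, then so does $\mu^*$, and $f(\mu)=f(\mu^*)=\cO(\epsilon^{r'})$. By~\eqref{eq:taylor} and polarization, $r\ge r'$.

Now compare the two expansions of $f(\lambda+\xi)$, for $\xi$ with small bounded density and zero marginals. By polarization, $\partial^{r'}f-r'!\,h_{r'}$ annihilates all products of such measures. In other words, it becomes zero when we subtract its mean successively in each of the $2r'$ coordinates. So it is a sum of kernels, each independent of some coordinate.

The connected component of $\partial^{r'}f$ is therefore $r'!\,h_{r'}\ne0$. Hence $\partial^{r'}f$ is not decomposable, and $r=r'$.
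\end{proof}

\subsection{Proof of Lemma~\ref{lem:coordinates}}\label{sec:cumulants}

Let $|\pi|=j$, and sample $j$ independent points $(x_i,y_i)$ from a permuton $\mu=\lambda+\xi$. By~\eqref{eq:free}, $t_\pi(\mu)$ is a linear combination of expectations $\EE\prod_{v\in V}F_v$ of the following kind. The set $V$ consists of \emph{$x$-vertices}, which are disjoint subsets of $[j]$ of size at least two, and \emph{$y$-vertices}, which form another such family. The factor $F_v\in C[v]$ is evaluated at $x_v$ or $y_v$, respectively. If $V$ is empty the expectation is constant, so assume that it is not.

An index $i\in[j]$ that belongs to an $x$-vertex and to a $y$-vertex is an \emph{edge} between them. For $U\subseteq V$, let $E(U)$ be the set of edges with both ends in $U$, and let $m_U:=\EE\prod_{v\in U}F_v$. This is a statistic.

In $m_U$, a point with index outside $E(U)$ enters through at most one coordinate, so we may integrate it against $\lambda$. Expanding $\mu=\lambda+\xi$ at the other indices gives
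\[
m_U=\sum_{S\subseteq E(U)}m(U,S)\;,
\]
where $m(U,S)$ is the integral with $\xi$ at the indices in $S$ and $\lambda$ elsewhere. As $\lambda$ is a product measure, $m(U,S)$ factors over the components of the graph $(U,S)$. Therefore
\begin{equation}\label{eq:cumulants}
m_U=\sum_{P\text{ partition of }U}\ \prod_{U'\in P}\kappa_{U'}\;,\qquad\text{where}\quad
\kappa_U:=\sum_{S:\ (U,S)\text{ connected}}m(U,S)\;.
\end{equation}

This is the moment--cumulant relation. So $\kappa_U$ is the joint cumulant of $(F_v)_{v\in U}$, and in particular it is a polynomial in the $m_{U'}$ with $U'\subseteq U$. It vanishes if $E(U)$ is empty, because each $F_v$ has mean zero.

If $(U,S)$ is connected and $S\ne\emptyset$, then integrating out the indices outside $S$ turns each $F_v$ into an element of $C_{|v\setminus S|}[v\cap S]$. Their product is a connected kernel on $S$, since $|v|\ge2$ for every $v$. After symmetrizing, we see that $\kappa_U$ is a connected statistic.

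Consider a nonzero term of~\eqref{eq:cumulants} for $U=V$ with at least two parts. Every part contains an edge, and this index is used by no other part. So each factor $\kappa_{U'}$ involves at most $j-1$ indices and is a polynomial in elements of $\cA_{j-1}$. Hence $m_V-\kappa_V$ is such a polynomial too. If $j\le3$, there is at most one $x$-vertex, so $m_V=\kappa_V$.

Let $w_\pi$ be the linear combination of the $\kappa_V$ that corresponds to $t_\pi$. Identities between statistics extend from permutons to all measures, so the first statement of the lemma holds. The second is Lemma~\ref{lem:connected}.

Finally, $D_sw_\pi=D_st_\pi$ for $s\ge|\pi|$. This is zero for $s>|\pi|$, and it is the class of $s!\,\1_\pi$ for $s=|\pi|$. By Lemma~\ref{lem:primitive}, these classes are linearly independent for the Lyndon patterns of size $s$. Looking at the largest size in a linear relation, we conclude that the $w_\pi$ are linearly independent, and so are the constant and the $t_\pi$ for $\pi\in\cL$.\qed

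\subsection{Proof of Lemma~\ref{lem:descent}}

It suffices to show that if $t\ge1$ and $D_{t+1}f=0$, then $D_t(f-\tilde f)=0$ for some $\tilde f\in\cA_t$. Subtracting $\tilde f$ does not change the higher derivatives, so we can then apply this for $t=s-1,\dots,1$.

Represent $f$ by a symmetric order kernel $h$ in $m>t$ variables. Let $h_t$ be obtained by integrating all but $t$ of them against $\lambda$. Then $\partial^tf$ is a positive multiple of $h_t$ plus functions of fewer variables, and similarly for $t+1$. In particular $h_{t+1}$ is decomposable.

When $x_a$ increases slightly inside a chamber, the value of $h$ changes only if $x_a$ passes one of the $m-t$ integrated points. Therefore
\[
\frac{\partial h_t}{\partial x_a}(z)=(m-t)\int_0^1\Big(h_{t+1}\big(z,(x_a^-,y)\big)-h_{t+1}\big(z,(x_a^+,y)\big)\Big)\,\mathrm{d}y\;,
\]
where $x_a^\pm$ denote one-sided limits.

Consider one product $h'(z_T)h''(z_{[t+1]\setminus T})$ in a decomposition of $h_{t+1}$, written so that $t+1\notin T$. If $a\in T$, the two limits agree and the product contributes nothing. If $a\notin T$, it contributes $h'(z_T)$ times a kernel on the nonempty set $[t]\setminus T$. So $\partial h_t/\partial x_a$ is decomposable, and by symmetry so is $\partial h_t/\partial y_a$.

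For $t=1$ this means that $h_1$ is constant, so $\partial^1f=0$ and we take $\tilde f=0$. For $t\ge2$, use~\eqref{eq:tensor} to view the class of $h_t$ as a polynomial whose coefficients are order kernels modulo decomposable ones. Its gradient vanishes, so it is constant. Thus $h_t$ agrees with an order kernel modulo decomposable kernels, and by averaging we may take this order kernel to be symmetric. A multiple of it defines the required $\tilde f\in\cA_t$.\qed

\end{document}
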